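\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathfrak n}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Nilmanifolds at infinity in nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

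\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a nonabelian simply connected nilpotent Lie group $N$, and let $\kappa$ be the supremum of $\scal^2/|\Ric|^2$ over the left-invariant metrics on $N$. We prove that $\Gamma\backslash N$ is the cross-section of an end with nonnegative Ricci curvature and sublinear diameter growth if and only if $\kappa<1$. We also show that any such end, with arbitrary cross-section, whose fundamental group maps onto $\Gamma$ has volume growth of order at least $1+\kappa$. This is optimal whenever $\kappa<1$. No symmetry or sectional curvature bound is assumed. As an application, growth of order less than $4/3$ forces the fundamental group of the end to be virtually abelian.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Calabi and Yau \cite{Y}, an open manifold with $\Ric\ge0$ has at least linear volume growth. The Ricci-flat metric of Tian and Yau \cite{TY} on the complement of a smooth cubic in $\mathbb{CP}^2$ grows only slightly faster. Its end is a half-line times a Heisenberg nilmanifold, its distance spheres have diameter of order $r^{1/3}$, and its balls have volume of order $r^{4/3}$ (see \cite{H}). This raises two questions: which other nilmanifolds can appear at infinity in this way, and how much volume growth is forced by the topology at infinity?

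Wei \cite{W} showed that every nilmanifold appears after multiplication by a sphere of large dimension. For complete manifolds $M$ with $\Ric\ge0$ and sublinear diameter growth, Navarro, Pan and Zhu recently proved that $\pi_1(M)$ is virtually abelian if the relative volume growth is subquadratic \cite{NPZ1}, or if $\dim M<12$ \cite{NPZ2}. The Tian--Yau metric shows that both statements fail for the fundamental group of the end. For ends, we know of no earlier result that excludes a nilmanifold or improves the linear bound.

In this paper we answer both questions for ends with $\Ric\geq0$ and sublinear diameter growth, which we call \emph{thin}. Let $\Gamma$ be a lattice in a simply connected nilpotent Lie group $N$ with nonabelian Lie algebra $\n$, and set
\begin{equation}\label{kappa}
\kappa(\n)=\sup\left\{\frac{\scal(h)^2}{|\Ric(h)|^2}: h \text{ a left-invariant metric on } N\right\}.
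\end{equation}
Our main result is that $\Gamma\backslash N$ is the cross-section of a thin end if and only if $\kappa(\n)<1$ (Theorem \ref{main}). Along the way we prove that any thin end whose fundamental group maps onto $\Gamma$ has volume growth at least $r^{1+\kappa(\n)-o(1)}$, and that this exponent is optimal for every $\n$ with $\kappa(\n)<1$ (Theorem \ref{volume}). In particular, $4/3$ is the least order of growth of a thin end whose fundamental group is not virtually abelian (Corollary \ref{gap}). In Section \ref{exa} we deduce that all nilmanifolds of dimension $\le5$ occur, as do some of arbitrarily high step, while a certain one of dimension $6$ does not.

The number $\kappa(\n)$ enters through Lauret's stratification of the space of Lie brackets \cite{L3}. We borrow from \cite{L3,L4} the device of pairing a curvature identity with the label $\beta$ of the stratum, and from B\"ohm and Lafuente \cite{BL1} the $\beta$-weighted volume. Our use of the radial Ricci curvature is close to that in \cite{NPZ2}, where it is applied to asymptotic cones of the universal cover. We work on the end itself, with a flat $\n$-valued $1$-form constructed in Section \ref{structure}. This gives error terms which are a power of the relative diameter, as needed in the borderline case $\kappa(\n)=1$.

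\section{Ends of nonnegative Ricci curvature}\label{ends}

By an \emph{end} we mean a complete Riemannian manifold with boundary $E^n$ diffeomorphic to $\Sigma\times[0,\infty)$, where the \emph{cross-section} $\Sigma$ is closed and connected. Let $\rho$ be the distance to $\partial E$, let $V(r)$ be the volume of $\{\rho\le r\}$, and let $\delta(r)$ be the diameter in $E$ of $\{\rho=r\}$.

\begin{definition}
An end is \emph{thin} if $\Ric\ge0$ and $\delta(r)=o(r)$.
\end{definition}

In this section $E$ is thin. Fix a ray $\sigma$ with $\rho(\sigma(t))=t$, and put
\begin{equation}\label{eps}
\e(r)=\sup_{t\ge0}\frac{1+\delta(t)}{r+t}.
\end{equation}
Then $\e(r)$ decreases to $0$ and $r\e(r)$ is nondecreasing.

Working \emph{at scale $r$} means dividing distances by $r$ and multiplying the volume measure by the constant which gives $\{1/2<\rho<2\}$ measure one. We then write $\e=\e(r)$, $o=\sigma(r)$ and $U_K=\{1/K<\rho<K\}$. Estimates at scale $r$ are asserted on $U_K$, for each fixed $K$ and all large $r$. Their hypotheses are understood to hold on $U_{2K}$. The positive constants $c,C$, and those implicit in $\asymp$ and $O(\cdot)$, may depend on $K$ but never on $r$.

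Every point of $U_K$ is within $C\e$ of the point of $\sigma$ on the same level. By volume comparison, $U_K$ therefore has measure at most $C$, and balls of a fixed radius have measure at least $c$. Since $\Delta\rho\le(n-1)/\rho$, it follows that
\begin{equation}\label{slab}
|\{t_1<\rho<t_2\}|\le C(t_2-t_1).
\end{equation}
We use freely the local Poincar\'e, Sobolev and mean value inequalities (see \cite{B,SC}). For a $1$-form $\omega$, the Bochner formula and Moser iteration give
\begin{equation}\label{ell}
\sup_{U_K}|\omega|+\|\nabla\omega\|_{L^2(U_K)}\le C\big(\|\omega\|_{L^2(U_{2K})}+\Lambda\big),\qquad \Lambda=\sup_{U_{2K}}(|d\omega|+|d^*\omega|).
\end{equation}
(Test against $\chi^2(\Lambda^2+|\omega|^2)^p\omega$, with $\chi$ a cutoff function.)

The second part of the next lemma is in the spirit of Sormani \cite{S}.

\begin{lemma}\label{loops}
At scale $r$, the following hold.
\begin{itemize}
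\item[(i)] $\pi_1(B(o,7\e))\to\pi_1(E)$ is onto.
\item[(ii)] Any loop at $o$ in $U_K$ of length $\le L$ is homotopic in $E$ to a product of at most $C(K,L)$ loops at $o$ of length $\le1/10$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The ball $B=B(o,7\e)$ contains $\{\rho=1\}$, and any point of $\{\rho>1\}\setminus B$ can be joined to $\sigma$ within $\{\rho>1\}$. Hence the preimages of $\{\rho<1\}\cup B$ and $\{\rho>1\}\cup B$ in the universal cover $\tilde E=\tilde\Sigma\times[0,\infty)$ are connected. By Mayer--Vietoris, so is the preimage of $B$.

(ii) Return to the unscaled metric, lift $\sigma$ to $\tilde\sigma$, and put $|\gamma|_t=d(\tilde\sigma(t),\gamma\tilde\sigma(t))$ for $\gamma\in\pi_1(E)$. There is $a=a(n)\in(0,1/10)$ such that, if $|\gamma|_t\le4at$, then any minimal geodesic from $\tilde\sigma(t)$ to $\gamma\tilde\sigma(t)$ stays in $\{|\rho-t|\le at/10\}$. Otherwise, let $a\to0$ and divide distances by $at$. A limit space contains a line, so it splits as $\R\times Y$ by \cite{CC1}. The limit of $\rho-t$ is $1$-Lipschitz and is the parameter on this line, so it is the $\R$-coordinate. This coordinate is constant on a minimal geodesic joining points of the same level, a contradiction.

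For large $t$, such a geodesic thus stays within $at/5$ of the orbit of $\tilde\sigma(t)$. Cutting it into eight pieces, we write $\gamma$ as a product of eight elements of $S_t=\{|\cdot|_t\le at\}$. In particular $S_{t'}\subset S_t^8$ when $|t'-t|\le at$, and so $S_{t'}\subset S_r^C$ for $r/K\le t'\le Kr$. Now subdivide the given loop into short arcs and join the division points to $\sigma$. This writes its class as a bounded product of elements of such sets $S_{t'}$.
\end{proof}

As in \cite{LT}, take harmonic functions on $\Sigma\times[0,i]$ which vanish on $\partial E$ and are constant on the other boundary component. Suitably normalized, they subconverge to a harmonic function $\phi\ge0$ on $E$ with flux one. At scale $r$, we multiply $\phi$ by a constant so that the flux is again one. The following properties pass to the limit: the maximum and the minimum of $\phi$ on $\{\rho=t\}$ are nondecreasing in $t$, and $\int_S|\nabla\phi|^2\le\osc_S\phi$ for compact sets $S$.

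\begin{lemma}\label{phi}
At scale $r$ we have $|\nabla\phi|\le C$, $\|\Hess\phi\|_2\le C$, and
$$\phi(y)-\phi(x)\ge c(\rho(y)-\rho(x))-C\e\qquad\text{whenever }\rho(y)\ge\rho(x).$$
\end{lemma}

\begin{proof}
Let $\omega(a)$ be the oscillation of $\phi$ on $B(x,a)$. The mean value inequality for $|\nabla\phi|^2$ gives, for $a<a'\le\rho(x)/10$,
$$\omega(a)\le C(a'-a)^{-n/2}\omega(a')^{1/2}\le\tfrac12\omega(a')+C(a'-a)^{-n}.$$
By iteration $\omega(\rho(x)/20)\le C$, and the first two bounds follow from (\ref{ell}). On $S=\{t_1\le\rho\le t_2\}$ we have $\int_S\la\nabla\phi,\nabla\rho\ra=t_2-t_1$. Cauchy--Schwarz and (\ref{slab}) then give $\osc_S\phi\ge c(t_2-t_1)$. The last bound follows, since $\phi$ oscillates by at most $C\e$ on each level of $\rho$.
\end{proof}

Thus $\phi:E\to[0,\sup\phi)$ is proper. At scale $r$, the preimage of an interval of length $\e$ has diameter and measure at most $C\e$. For a function $f$ on $E$ we define two functions of $t$:
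$$[f](t)=\int_{\phi=t}\frac{f}{|\nabla\phi|},\qquad \bar f=[f|\nabla\phi|^2].$$
Then $\int[f]\,dt=\int f$, and $\bar f$ is an average because the flux is one. By the divergence theorem,
\begin{equation}\label{der}
[\la X,\nabla\phi\ra]'=[\dv X],\qquad \bar f'=[\la\nabla f,\nabla\phi\ra],\qquad \bar f''=[\Delta f].
\end{equation}
In particular $\|\bar f'\|_{2}\le\|\nabla f\|_2$. Norms of functions of $t$ are taken over $\phi(U_K)$.

\begin{lemma}\label{poinc}
At scale $r$, $\|f-\bar f\circ\phi\|_{L^2(U_K)}\le C\e\|\nabla f\|_{L^2(U_{2K})}$.
\end{lemma}

\begin{proof}
Cut the range of $\phi$ into intervals $I$ of length $\e$. Each $\phi^{-1}(I)$ lies in a ball $B$ of radius and measure at most $C\e$, and these balls have bounded overlap. If $f_B$ is the mean of $f$ on $B$, then
$$\sup_I|\bar f-f_B|\le\frac1\e\int_I|\bar f-f_B|+\int_I|\bar f'|\le C\int_B|\nabla f|\le C\e^{1/2}\|\nabla f\|_{L^2(B)}.$$
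Combine this with the Poincar\'e inequality on $B$ and sum over $I$.
\end{proof}

Let $u>0$ be defined by $u^2=\overline{|\nabla\phi|^2}$. The Bochner formula gives
\begin{equation}\label{boch}
uu''+u'^2\ge[|\Hess\phi|^2].
\end{equation}
At scale $r$ the function $u^2$ is convex and bounded, hence uniformly Lipschitz. Also $u^{-2}\le[1]$ by Cauchy--Schwarz, so $u^{-2}$ has bounded mean on intervals of length $\e$. Using Lemma \ref{poinc}, we conclude that
\begin{equation}\label{u}
u\asymp1,\qquad |u'|\le C,\qquad \|[1]-u^{-2}\|_1\le C\e.
\end{equation}
In the unscaled metric, put $A=1/u$ and let $R$ be a primitive of $A$. These play the roles of area and radius. Indeed, undoing the scaling in (\ref{u}) and Lemma \ref{phi} gives, at $t=\phi(\sigma(r))$,
\begin{equation}\label{AR}
R\asymp r,\qquad RA\asymp V(2r)-V(r/2).
\end{equation}
At scale $r$, the function $R$ is replaced by $R/r$, and $R'=1/u$ still holds.

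\section{Strata of nilpotent Lie algebras}\label{strata}

From now on, $\n$ is a nonabelian nilpotent Lie algebra of dimension $m$, and $\kappa=\kappa(\n)$. A basis identifies its bracket with $\mu=(\mu_{ij}^k)\in\Lambda^2(\R^m)^*\otimes\R^m$. The group $\mathrm{GL}_m(\R)$ acts by $g\cdot\mu=g\mu(g^{-1}\cdot,g^{-1}\cdot)$, and we denote the derived action by $\pi$. Let $\|\mu\|^2=\sum_{i,j,k}(\mu_{ij}^k)^2$. The left-invariant metric for which the basis is orthonormal satisfies
\begin{equation}\label{mm}
\tr(\Ric_\mu X)=\tfrac14\la\pi(X)\mu,\mu\ra,\qquad\scal_\mu=-\tfrac14\|\mu\|^2
\end{equation}
for every matrix $X$ (see \cite[Section 4]{L4}). We need the following part of the stratification theorem.

\begin{theorem}[{\cite[Section 2]{L3}; see also \cite{BL2}}]\label{strat}
There are a basis $e_1,\dots,e_m$ of $\n$ and a diagonal matrix $\beta$, with entries $\beta_1\le\dots\le\beta_m$ and $\tr\beta=-1$, such that:
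\begin{itemize}
\item[(i)] $\beta_k-\beta_i-\beta_j\ge|\beta|^2$ whenever $\mu_{ij}^k\ne0$.
\item[(ii)] $\beta+|\beta|^2I$ is positive definite.
\item[(iii)] $0\notin\overline{H_\beta\cdot\mu_0}$. Here $\mu_0$ keeps only those $\mu_{ij}^k$ for which equality holds in {\rm(i)}, and $H_\beta$ is the connected group with Lie algebra $\{X:[X,\beta]=0,\ \tr X\beta=0\}$.
\end{itemize}
\end{theorem}

We fix such a basis. If $W_k\subset\n^*$ is spanned by the dual vectors $e^1,\dots,e^k$, then $dW_k\subset\Lambda^2W_{k-1}$ by (i) and (ii). The next facts are known (compare \cite{BL1}), and we include the short proof.

\begin{lemma}\label{git}
\begin{itemize}
\item[(i)] If $g$ is lower triangular with diagonal entries $e^{x_1},\dots,e^{x_m}$, then $\sum\beta_ax_a\le\log\|g\cdot\mu\|+C$.
\item[(ii)] Some $\mu_1\in\overline{H_\beta\cdot\mu_0}$ has $\Ric_{\mu_1}=\frac14\|\mu_1\|^2\beta$.
\item[(iii)] $\kappa=|\beta|^{-2}\ge1/3$.
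\end{itemize}
\end{lemma}

\begin{proof}
The bracket $g\cdot\mu$ again satisfies Theorem \ref{strat}(i), and $(g\cdot\mu)_0=g_0\cdot\mu_0$, where $g_0$ is the block diagonal part of $g$ with respect to the eigenspaces of $\beta$. Put $y=\sum\beta_ax_a$. Then $g_0=\exp(y\beta/|\beta|^2)h$ with $h\in H_\beta$, so $\|g\cdot\mu\|\ge e^y\|h\cdot\mu_0\|\ge ce^y$. This proves (i).

Let $\mu_1$ have least norm in $\overline{H_\beta\cdot\mu_0}$. By (\ref{mm}), $\Ric_{\mu_1}$ commutes with $\beta$ and is orthogonal to the Lie algebra of $H_\beta$. It is therefore a multiple of $\beta$, and taking traces gives (ii).

Every inner product on $\n$ corresponds to some $g\cdot\mu$ as above, and (\ref{mm}) gives $\tr(\Ric\beta)\ge|\beta|^2|\scal|$. Hence $|\Ric|\ge|\beta||\scal|$. Equality holds at $\mu_1$, which lies in the closure of $\mathrm{GL}_m(\R)\cdot\mu$ because $\mu_0=\lim_{t\to\infty}e^{-t(\beta+|\beta|^2I)}\cdot\mu$. Finally, $|\beta|^2\le\beta_k-\beta_i-\beta_j\le\sqrt3|\beta|$ for some distinct $i,j,k$.
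\end{proof}

\section{Structure of thin ends}\label{structure}

Let $\Gamma$ be a lattice in the simply connected group $N$ with Lie algebra $\n$. We begin with a construction.

\begin{proposition}\label{const}
Suppose that $\kappa<1$ and let $1+\kappa<\nu<2$. Then there is an end with cross-section $\Gamma\backslash N$ for which $\Ric>0$, $V(r)\asymp r^\nu$ and $\delta(r)=O(r^\gamma)$ for some $\gamma<1$.
\end{proposition}

\begin{proof}
The matrix $D=I+\kappa\beta$ is positive definite, and $\tr D=\tr D^2=m-\kappa$. Choose $\tau\in(0,1)$ such that $\lambda=I-\tau D$ has trace $\nu-1$, and consider
$$g=dr^2+\sum_a r^{2\lambda_a}(e^a)^2.$$
The bracket in an orthonormal basis at level $r$ is $\mu_r=r^\lambda\cdot\mu$, and $r\mu_r\to\mu_0$ as $r\to\infty$. The shape operator is $\lambda/r$. The mixed Ricci terms are multiples of $\tr(\lambda\ad X)$, which vanishes since $\ad X$ is strictly triangular. The Riccati and Gauss equations give
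\begin{align*}
r^2\Ric(\partial_r,\partial_r)&=\tr\lambda-\tr\lambda^2=\tau(1-\tau)(m-\kappa)>0,\\
r^2\Ric|_{\n}&=\Ric_{r\mu_r}+(2-\nu)\lambda
=\Ric_{r\mu_r}-(2-\nu)\tau\kappa\beta+(2-\nu)(1-\tau)I.
\end{align*}
By Lemma \ref{git}(ii), we may first change the basis by a positive multiple of an element of $H_\beta$ so that $\Ric_{\mu_0}$ is arbitrarily close to $(2-\nu)\tau\kappa\beta$. Then $\Ric>0$ for large $r$. The growth estimates hold because $\tr\lambda=\nu-1$ and all $\lambda_a<1$.
\end{proof}

\begin{remark}
Suppose that $\kappa<1$ and $\n$ has a nilsoliton, scaled so that $\Ric_\mu+(1-\kappa)I$ is a derivation. With $\lambda=-\Ric_\mu/(1-\kappa)$, the same computation gives a Ricci-flat thin end with $V(r)\asymp r^{1+\kappa}$. Special holonomy metrics of this form appear in \cite{GLPS}.
\end{remark}

We now show that an arbitrary thin end $E$, with an epimorphism $\pi_1(E)\to\Gamma$, carries forms which behave like the $e^a$ above. We identify $1$-forms with vector fields.

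\begin{lemma}\label{transport}
At scale $r$, let $\omega$ be a $1$-form with $|\omega|\le C$, $\|\nabla\omega\|_2\le C$ and $\|\omega(\nabla\phi)\|_2+\|d\omega(\nabla\phi,\cdot)\|_2\le C\e$. Put $g=\overline{|\omega|^2}$ and $\eta=[\omega(\nabla\phi)^2]$. Then
\begin{equation}\label{tr}
\big\|\tfrac12g'+[\Hess\phi(\omega,\omega)]-\eta'\big\|_1\le C\e,\qquad0\le\eta\le C\e^{1/2},
\end{equation}
and $\max g\le C(\min g+\e^{1/2})$.
\end{lemma}

\begin{proof}
The first bound follows from (\ref{der}) and the identity
$$\tfrac12\la\nabla|\omega|^2,\nabla\phi\ra+\Hess\phi(\omega,\omega)=\dv(\omega(\nabla\phi)\omega)+\omega(\nabla\phi)d^*\omega+d\omega(\nabla\phi,\omega).$$
On an interval of length $\e$, the mean of $\eta$ is at most $C\e$. Its variation there is at most $C\e^{1/2}$, since $\dv(\omega(\nabla\phi)\omega)$ is bounded in $L^2$. This gives the second bound. By Lemma \ref{poinc}, $|[\Hess\phi(\omega,\omega)]|\le[|\Hess\phi|]\,g$ up to an error $O(\e)$ in $L^1$. Gronwall's inequality for $g-2\eta$ gives the last assertion.
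\end{proof}

Since $N$ is contractible, there are smooth equivariant maps $F:\tilde E\to N$. For $\alpha\in\n^*$, viewed as a left-invariant form, $F^*\alpha$ descends to a form $\theta^\alpha$ on $E$. Define
$$G(t)(\alpha,\alpha')=\overline{\la\theta^\alpha,\theta^{\alpha'}\ra}(t),$$
and at scale $r$ write $\|\alpha\|^2=G(\phi(o))(\alpha,\alpha)$.

\begin{proposition}\label{frame}
One can choose $F$ so that, at every large scale $r$, $\|\cdot\|$ is a norm and the following hold for all $\alpha\in\n^*$:
\begin{itemize}
\item[(i)] $G(t)(\alpha,\alpha)\asymp\|\alpha\|^2$.
\item[(ii)] $|\theta^\alpha|\le C\|\alpha\|$ and $\|\nabla\theta^\alpha\|_2\le C\|\alpha\|$.
\item[(iii)] $|d^*\theta^\alpha|\le C\e\|\alpha\|$ and $\|\theta^\alpha(\nabla\phi)\|_2\le C\e\|\alpha\|$.
\item[(iv)] $\|d\alpha\|\le C\|\alpha\|$, for the induced norm on $\Lambda^2\n^*$.
\end{itemize}
\end{proposition}

\begin{proof}
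Assume the statement for $\alpha\in W:=W_{k-1}$. We arrange it for $W_k$. Replacing $F$ by $F\exp(fe_k)$, with $f$ a function on $E$, adds $df$ to $\theta^\alpha$ for $\alpha\in e^k+W$ and does not change $\theta^\alpha$ for $\alpha\in W$. We first choose $f$ on one annulus at a time. Let $\Omega=\phi^{-1}[t_1,t_2]$, where the $t_i$ are regular values such that $U_{K_0}\subset\Omega\subset U_{2K_0}$, for a large absolute constant $K_0$.

\emph{Step 1.} Let $\alpha\in W_k$ and $\omega=\theta^\alpha+df$ on $\Omega$. We claim that
\begin{equation}\label{two}
\|d\alpha\|\le C\|\omega\|_{L^2(U_2)},\qquad\inf_{f'}\|\theta^\alpha+df'\|_{L^2(\Omega)}\le C\sup_{U_2}|\omega|.
\end{equation}
Recall that $d\alpha\in\Lambda^2W$. By Lemma \ref{poinc}, the pointwise Gram matrix of the forms coming from $W$ is $O(\e)$-close in $L^2$ to $G\circ\phi$. So, for a cutoff $\chi$ supported in $U_2$,
$$c\|d\alpha\|^2\le\int\chi^2|d\omega|^2=\int\la\omega,d^*(\chi^2F^*d\alpha)\ra\le C\|\omega\|_{L^2(U_2)}\|d\alpha\|.$$
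This is the first inequality.

For the second, put $M=\sup_{U_2}|\omega|$. Let $N'$ be the quotient of $N$ whose Lie algebra is dual to $W$, with the left-invariant metric given by $\|\cdot\|$. Its structure constants are bounded. Coning in exponential coordinates thus fills any loop of bounded length in $N'$ by a disc of bounded area. Let $\gamma$ be a loop of bounded length in $U_{8K_0}$ which is contractible in $E$. Then $F$ sends a lift of $\gamma$ to a closed loop whose projection to $N'$ has bounded length, and Stokes' theorem gives $|\int_\gamma\theta^\alpha|\le C\|d\alpha\|\le CM$. On loops at $o$ of length $\le1/10$ we have $|\int\theta^\alpha|=|\int\omega|\le M$. By Lemma \ref{loops}(ii), the bound $CM$ therefore holds for all loops at $o$ in $U_{8K_0}$ of bounded length. By subdivision, every loop $\gamma$ at $o$ in $U_{4K_0}$ satisfies
$$\Big|\int_\gamma\theta^\alpha\Big|\le C_1M(1+\operatorname{length}\gamma).$$
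Let $f'(y)$ be the infimum of $C_1M\operatorname{length}\gamma-\int_\gamma\theta^\alpha$ over paths $\gamma$ from $o$ to $y$ in $U_{4K_0}$. Then $f'$ is finite and Lipschitz on $\Omega$, and $|\theta^\alpha+df'|\le C_1M$ almost everywhere. This proves (\ref{two}).

\emph{Step 2.} Let $\omega=\theta^\alpha+df$ minimize the $L^2(\Omega)$ norm over all $\alpha\in e^k+W$ and all $f$, and let $q$ be the minimum. Then $\omega$ is smooth and coclosed, and its normal component vanishes on $\partial\Omega$. If $q=0$, then $d\alpha=0$ by (\ref{two}). By Lemma \ref{loops}(i), $\alpha$ would then define a nonzero homomorphism $N\to\R$ vanishing on $\Gamma$, which is impossible. So $q>0$.

By (\ref{two}) and (\ref{ell}), on a smaller annulus we have
\begin{equation}\label{loc}
\|d\alpha\|\le Cq,\qquad|\omega|\le Cq,\qquad\|\nabla\omega\|_2\le Cq,\qquad\|\omega(\nabla\phi)\|_2\le C\e q.
\end{equation}
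For the last bound, note that $\omega$ has zero flux through the levels of $\phi$. Hence $\omega(\nabla\phi)$ is orthogonal to all functions of $\phi$, and Lemma \ref{poinc} applies.

We claim that, for $\alpha'\in W$ and $\omega'=\omega+\theta^{\alpha'}$,
\begin{equation}\label{nondeg}
\overline{|\omega'|^2}\asymp q^2+\|\alpha'\|^2\quad\text{on }\phi(U_8).
\end{equation}
By the triangle inequality, we need only prove the lower bound when $\|\alpha'\|\le Cq$. In that case minimality, (\ref{two}) and (\ref{ell}) give
$$q\le C\sup_{U_2}|\omega'|\le C\|\omega'\|_{L^2(U_4)}+C\e q.$$
The form $\omega'/q$ satisfies the hypotheses of Lemma \ref{transport}, since $d\omega'$ is a combination of products of forms coming from $W$. Together with Lemma \ref{poinc}, this gives $\|\omega'\|^2_{L^2(U_4)}\le C\min\overline{|\omega'|^2}+C\e^{1/2}q^2$. The claim follows.

\emph{Step 3.} Let $\alpha_j,f_j,\omega_j,q_j$ be the data of Step 2 at scale $2^j$. Consecutive normalizations differ by bounded factors. Put $\alpha'=\alpha_{j+1}-\alpha_j$, $f'=f_{j+1}-f_j$ and $M=q_j+q_{j+1}+\|\alpha'\|$, so that
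$$df'=\omega_{j+1}-\omega_j-\theta^{\alpha'}.$$
Then $|\nabla f'|\le CM$, $|\Delta f'|\le C\e M$ and $\|\la\nabla f',\nabla\phi\ra\|_2\le C\e M$. By (\ref{der}), the level averages of $f'$ vary by at most $C\e M$. The levels have diameter at most $C\e$, so $\osc f'\le C\e M$. Adding constants to the $f_j$ successively, we may assume that $|f'|\le C\e M$. The Caccioppoli inequality and (\ref{ell}) now give
$$|\nabla f'|\le C\e M,\qquad\|\Hess f'\|_2\le C\e M.$$
Inserting this in the formula for $df'$ and using (\ref{nondeg}) at both scales, we obtain $M\asymp q_j\asymp q_{j+1}$.

Take a partition of unity $\chi_j$ near infinity consisting of functions of $\phi$, where $\chi_j$ is supported in $U_4$ at scale $2^j$ and has two bounded derivatives in $\phi$. Put $f=\sum\chi_jf_j$, extended smoothly to $E$. At scale $2^j$, the gradient and the Laplacian of $f-f_j$ are $O(\e q_j)$ pointwise on $U_8$, and its Hessian is $O(\e q_j)$ in $L^2$. For the map $F\exp(fe_k)$ we have $\theta^{\alpha_j}=\omega_j+d(f-f_j)$. So (\ref{loc}) and (\ref{nondeg}) give (i)--(iv) for $W_k$ on $U_4$. By (i), the norms at neighbouring scales are comparable, and the statement follows for every $K$ and all large $r$.
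\end{proof}

\section{Volume growth}\label{growth}

We keep the setting of Proposition \ref{frame}. At scale $r$, call a function $f(t)$ \emph{negligible} if $|\int\psi f\,dt|\le C\e^{1/4}\|\psi\|_{H^1}$ for all $\psi$ compactly supported in $\phi(U_K)$. Examples are functions which are $O(\e^{1/4})$ in $L^1$, and derivatives of functions which are $O(\e^{1/4})$ in $L^2$. Negligible functions remain so when multiplied by functions bounded in $H^1$. We write $\approx$ and $\gtrsim$ for $=$ and $\ge$ up to negligible terms.

Let $\alpha^1,\dots,\alpha^m$ be any basis of $\n^*$ obtained from $e^1,\dots,e^m$ by an orthogonal matrix. The Gram--Schmidt process for $G(t)$ gives an orthonormal basis
$$\hat\alpha^a(t)\in e^{x_a(t)}\alpha^a+\operatorname{span}(\alpha^1,\dots,\alpha^{a-1}),\qquad x_a'=-\tfrac12G'(\hat\alpha^a,\hat\alpha^a).$$
At scale $r$, the form $G$ is bounded in $H^1$ and uniformly positive with respect to $\|\cdot\|$. Hence the $\hat\alpha^a$ are bounded in $H^1$ and the $x_a$ have bounded oscillation, uniformly in the choice of basis.

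Along the level $\{\phi=t\}$, put $\vartheta^0=d\phi/u(t)$ and $\vartheta^a=\theta^{\hat\alpha^a(t)}$ for $a\ge1$. By Lemma \ref{poinc}, Proposition \ref{frame}, (\ref{der}) and the polarization of (\ref{tr}),
\begin{gather}
\|\la\vartheta^a,\vartheta^b\ra-\delta_{ab}\|_2\le C\e\qquad(0\le a,b\le m),\label{on}\\
[\Hess\phi(\vartheta^0,\vartheta^0)]=u'/u,\qquad[\Hess\phi(\vartheta^a,\vartheta^a)]\approx x_a'\quad(a\ge1).\label{hess}
\end{gather}

In the unscaled metric we use the variable $s=\log R\ge s_0$, with $s_0$ large. We denote by $\mathcal I(s)$ any function of the form
$$\mathcal I(s)=C+C\int_{s_0}^s\e(e^{s'})^{1/4}\,ds'.$$
Thus $\mathcal I(s)=o(s)$, and $\mathcal I$ is bounded if $\delta(r)=O(r^\gamma)$ for some $\gamma<1$. Note also that $|x|\le Cs$. Fix a smooth $\zeta\ge0$ supported in $[-1,1]$ with integral one, and write $\tilde f(s)=\int f(s')\zeta(s'-s)\,ds'$.

\begin{lemma}\label{kasner}
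Uniformly in the basis $\alpha^a$ and for $p$ in a bounded subset of $\R^m$,
$$\log A\ge2\la p,x\ra-|p|^2s-\mathcal I(s).$$
\end{lemma}

\begin{proof}
At scale $r$, consider the bounded tensor
$$P=uu'\,\vartheta^0\otimes\vartheta^0+\frac uR\sum_{a\ge1}p_a\,\vartheta^a\otimes\vartheta^a.$$
Insert $|\Hess\phi|^2\ge2\la\Hess\phi,P\ra-|P|^2$ in (\ref{boch}). By (\ref{u}), (\ref{on}) and (\ref{hess}),
$$uu''+u'^2\gtrsim u'^2+\frac{2u}R\la p,x'\ra-\frac{|p|^2}{R^2}.$$
Multiplying by $R/u$ and using $R'=1/u$, we get $\mathcal W'\gtrsim0$, where
$$\mathcal W=Ru'+\log A-2\la p,x\ra+|p|^2\log R.$$
Rescaling changes $\mathcal W$ only by a constant. Testing with $\zeta(\log R-s)$ gives $d\tilde{\mathcal W}/ds\ge-C\e(e^s)^{1/4}$. The lemma follows by integration, because $\mathcal W-\tilde{\mathcal W}$ and $Ru'$ are bounded.
\end{proof}

Let $h_t$ be the inner product on $\n$ dual to $G(t)$. Let $\mu_t$ be the bracket in an $h_t$-orthonormal basis, and put $w=R^2\|\mu_t\|^2$. This quantity is scale invariant. By Proposition \ref{frame}, $w\le C$, and $w$ changes by a bounded factor within each scale. For the basis $\alpha^a=e^a$, Lemma \ref{git}(i) reads
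\begin{equation}\label{bracket}
\sum\beta_ax_a\le-s+\tfrac12\log w+C.
\end{equation}

\begin{theorem}\label{volume}
Let $E$ be a thin end whose fundamental group maps onto a lattice in a nonabelian simply connected nilpotent Lie group with Lie algebra $\n$. Then
$$\liminf_{r\to\infty}\frac{\log V(r)}{\log r}\ge1+\kappa(\n).$$
If $\delta(r)=O(r^\gamma)$ for some $\gamma<1$, then $V(r)\ge cr^{1+\kappa(\n)}$ for large $r$. When $\kappa(\n)<1$, the exponent cannot be improved.
\end{theorem}

\begin{proof}
Take $\alpha^a=e^a$ and $p_a=-\kappa\beta_a$ in Lemma \ref{kasner}. Since $|p|^2=\kappa$, we obtain from (\ref{bracket}) that
\begin{equation}\label{lower}
\log A\ge\kappa s-\kappa\log w-\mathcal I(s).
\end{equation}
Both bounds follow from $w\le C$ and (\ref{AR}). Optimality follows from Proposition \ref{const}.
\end{proof}

\begin{corollary}\label{gap}
If a thin end satisfies $\liminf\log V(r)/\log r<4/3$, then its fundamental group is virtually abelian.
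\end{corollary}

\begin{proof}
By the Margulis lemma of Kapovitch and Wilking \cite[Theorem 1]{KW}, the image of $\pi_1(B(o,7\e))$ in $\pi_1(B(o,1/2))$ is virtually nilpotent at large scales. By Lemma \ref{loops}(i), so is $\pi_1(E)$. If it is not virtually abelian, then the fundamental group of some finite cover of $E$ is a lattice in a nonabelian $N$. This cover is thin, since the preimage of $B(o,7\e)$ in it is connected. Theorem \ref{volume} and $\kappa\ge1/3$ give a contradiction.
\end{proof}

The Tian--Yau metric shows that $4/3$ is sharp even for ends of complete Ricci-flat manifolds.

\section{Ends over nilmanifolds}\label{class}

When the cross-section is $\Gamma\backslash N$ itself, the tangential Ricci curvatures give a bound in the opposite direction to (\ref{lower}).

\begin{lemma}\label{upper}
If $m=n-1$, then $\log A+c\int_{s_0}^sw\le s+\mathcal I(s)$.
\end{lemma}

\begin{proof}
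We work at scale $r$, with indices from $1$ to $m$. Derivatives of $\vartheta^a$ at points of $\{\phi=t\}$ are taken with $\hat\alpha^a(t)$ frozen. Put $z=\sum|\vartheta^a(\nabla\phi)|$. By (\ref{tr}) we have $[z^2]\le C\e^{1/2}$, and so
\begin{equation}\label{z}
\|[z]\|_2\le\big\|[z^2]^{1/2}[1]^{1/2}\big\|_2\le C\e^{1/4}.
\end{equation}
For $\omega=\theta^\alpha$, the Bochner formula can be written as
$$\tfrac12\Delta|\omega|^2=|\nabla\omega|^2+\Ric(\omega,\omega)-|d\omega|^2-(d^*\omega)^2-\dv\big(d\omega(\omega,\cdot)+(d^*\omega)\omega\big).$$
The last two terms have negligible level integrals, by Proposition \ref{frame}, (\ref{der}) and (\ref{z}). Put $S_{ab}=\frac12G'(\hat\alpha^a,\hat\alpha^b)$, so that $\|S\|_2\le C$. Polarizing and contracting with $G^{-1}$, we get
\begin{equation}\label{det}
(\tfrac12\log\det G)''\gtrsim\sum_a\big[|\nabla\vartheta^a|^2-|d\vartheta^a|^2\big]-2|S|^2.
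\end{equation}
By (\ref{u}) and (\ref{on}), $\sum[|d\vartheta^a|^2]\approx\frac12\|\mu_t\|^2u^{-2}$.

To estimate the covariant derivatives, let $T_{abc}=\la\nabla_{\vartheta^b}\vartheta^a,\vartheta^c\ra$. The Koszul formula takes the form
\begin{align*}
2T_{abc}={}&\vartheta^b\la\vartheta^a,\vartheta^c\ra+\vartheta^c\la\vartheta^a,\vartheta^b\ra-\vartheta^a\la\vartheta^b,\vartheta^c\ra\\
&+d\vartheta^a(\vartheta^b,\vartheta^c)-d\vartheta^c(\vartheta^b,\vartheta^a)-d\vartheta^b(\vartheta^c,\vartheta^a).
\end{align*}
For bounded $f$ and $\omega=\theta^\alpha$ with $\|\alpha\|\le1$, the function $[\la\omega,\nabla f\ra]=[f\omega(\nabla\phi)]'+[fd^*\omega]$ is negligible. Hence $[T_{abc}]\approx\tau_{abc}u^{-2}$, where
$$\tau_{abc}=\tfrac12(-\mu_{bc}^a+\mu_{ba}^c+\mu_{ca}^b)$$
is formed from the structure constants of $\mu_t$. The Killing form of $\n$ vanishes, so $|\tau|^2=\frac34\|\mu_t\|^2$. Now set
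$$P^a=\sum_bS_{ab}(d\phi\otimes\vartheta^b+\vartheta^b\otimes d\phi)+\sum_{b,c}\tau_{abc}\,\vartheta^b\otimes\vartheta^c.$$
The definition of $G$ and (\ref{der}) give the exact identities
$$[|\nabla\phi|^2\la\vartheta^a,\vartheta^b\ra]=\delta_{ab},\qquad[\la\nabla_{\nabla\phi}\vartheta^a,\vartheta^b\ra+\la\nabla_{\nabla\phi}\vartheta^b,\vartheta^a\ra]=2S_{ab}.$$
Terms bounded by $C|S|[z]$ or $C|S|^2[z^2]$ are negligible. It follows that
$$\sum[\la\nabla\vartheta^a,P^a\ra]\approx2|S|^2+|\tau|^2u^{-2}\approx\sum[|P^a|^2].$$
Using $|\nabla\vartheta^a|^2\ge2\la\nabla\vartheta^a,P^a\ra-|P^a|^2$ in (\ref{det}), we conclude that
\begin{equation}\label{det2}
(\tfrac12\log\det G)''\gtrsim\tfrac14\|\mu_t\|^2u^{-2}.
\end{equation}

Since $m=n-1$, (\ref{on}) says that $\sum_{a=0}^m\vartheta^a\otimes\vartheta^a$ is $O(\e)$-close in $L^2$ to the metric. As $\Delta\phi=0$, (\ref{hess}) gives
\begin{equation}\label{det3}
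(\tfrac12\log\det G)'=-\sum x_a'\approx u'/u=-dA/dR.
\end{equation}
Test (\ref{det2}) with $\psi=\zeta(\log R-s)$, and test (\ref{det3}) with $\psi'$, which is uniformly Lipschitz by (\ref{u}). Put $b=A/R$ and denote $d/ds$ by a dot. Since $dA/dR=b+\dot b$, $\|\mu_t\|^2u^{-2}dt=wb\,ds$ and $b\asymp\tilde b$, the result is the scale invariant inequality
$$\ddot{\tilde b}+\dot{\tilde b}\le(C\e^{1/4}-cw)\tilde b.$$
The bounded function $y=\dot{\tilde b}/\tilde b$ thus satisfies $\dot y+y+cw\le C\e^{1/4}$, and integration proves the lemma.
\end{proof}

In the borderline case we will need to improve the diameter growth.

\begin{lemma}\label{diam}
Let $\Sigma=\Gamma\backslash N$, and let $\pi_1(E)\to\Gamma$ be the natural isomorphism. If $\diam(\Gamma\backslash N,h_t)=O(R^\gamma)$ for some $0<\gamma<1$, then $\e(r)=O(r^{\gamma-1})$.
\end{lemma}

\begin{proof}
Call $t$ \emph{good} if $t\e(t)\le1+\delta(t)$. The function $\delta$ is upper semicontinuous, so the supremum in (\ref{eps}) is attained at some $t$. If $t>0$, then $t$ is good, because $\e(t)\le\e(r)(r+t)/t$. It is therefore enough to prove that $\delta(r)=O(r^\gamma)$ for good $r$. Suppose instead that $\delta(r)/r^\gamma\to\infty$ along a sequence of good radii $r\to\infty$.

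We work at these scales, with $t_0=\phi(o)$. The diameter $\ell$ of $(\Gamma\backslash N,h_{t_0})$ is $o(\e)$, while the level of $\rho$ through $o$ has diameter $\asymp\e$. Consider the map
$$\Phi=(\phi/u(t_0),F):E\longrightarrow\R\times(\Gamma\backslash N,h_{t_0}).$$
Its differential is bounded on $U_2$. Normalize the measure on the target by the same constant as on $E$, and let $a$ be the resulting area of $\Gamma\backslash N$.

Choose a ball $B_0=B(o,C\e)$ containing $\phi^{-1}[t_0,t_0+\e]$. Both sets have measure $\asymp\e$. The Jacobian $J$ of $\Phi$ satisfies $\|\nabla J\|_2\le C$, and $J^2\to1$ in mean on $B_0$ by (\ref{on}). By the Poincar\'e inequality, $J\to1$ in mean on $B_0$ for a suitable orientation. As $F:E\to\Gamma\backslash N$ is a homotopy equivalence, it has degree $\pm1$ on the regular levels of $\phi$. Integrating $J$ over $\phi^{-1}[t_0,t_0+\e]$ gives $a\ge c$.

Fix $\lambda\in(0,1)$ and let $B=B(o,\lambda\e)$. The local degree $f=\deg(\Phi,B,\cdot)$ is an integer-valued function with compact support. For large $r$, volume comparison gives
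$$\int f=\int_BJ\ge\tfrac12|B|,\qquad\int|Df|\le C\operatorname{Per}(B)\le\frac{C|B|}{\lambda\e}.$$
Let $f_0$ be the mean of $f$ over the slices $\Gamma\backslash N$. If $\int|Df|<a/2$, then $|f_0|<1/2$, and so $|f|\le2|f-f_0|$. The slices have bounded curvature by Proposition \ref{frame}(iv), so their Poincar\'e inequality gives $\int|f|\le C\ell\int|Df|$. This is impossible, since $\ell=o(\e)$. Hence $\int|Df|\ge a/2$, and
\begin{equation}\label{atom}
|B(o,\lambda\e)|\ge c\lambda\,|B(o,\e)|
\end{equation}
for large $r$, with $c$ independent of $\lambda$.

Divide distances by $\e$ and pass to a measured limit. By \cite{CC1,CC2} it splits as $\R\times Y$ with a product measure. As in Lemma \ref{loops}, the rescaled function $\rho-\rho(o)$ converges to the first coordinate, so $Y$ is not a point. A doubling measure on such a length space has no atoms. The ball of radius $\lambda$ about the base point thus has measure $o(\lambda)$, contradicting (\ref{atom}).
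\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in a nonabelian simply connected nilpotent Lie group $N$ with Lie algebra $\n$. The following are equivalent:
\begin{itemize}
\item[(i)] $(\Gamma\backslash N)\times[0,\infty)$ has a complete metric with $\Ric\ge0$ and sublinear diameter growth.
\item[(ii)] It has such a metric with $\Ric>0$.
\item[(iii)] $\kappa(\n)<1$.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition \ref{const}, it only remains to show that (i) implies (iii). From (\ref{lower}) and Lemma \ref{upper} we get
\begin{equation}\label{final}
(\kappa-1)s+c\int_{s_0}^sw\le\kappa\log w+\mathcal I(s).
\end{equation}
Since $w\le C$ and $\mathcal I(s)=o(s)$, this forces $\kappa\le1$.

Suppose that $\kappa=1$, so that $|\beta|=1$, and view $\beta$ as a vector. For a given $s$, let $e^{-2\xi_1},\dots,e^{-2\xi_m}$ be the eigenvalues of the matrix $G(e^a,e^b)$. Apply Lemma \ref{kasner} to a basis of eigenvectors, with $p=\xi/s$. Together with Lemma \ref{upper}, it gives
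$$|\xi|^2\le s(\log A+\mathcal I(s))\le s^2+o(s^2).$$
The triangular matrix which orthonormalizes $e^1,\dots,e^m$ has eigenvalues $e^{x_a}$ and singular values $e^{\xi_a}$. By Weyl's inequalities, $x$ is a convex combination of permutations of $\xi$. After reordering $\xi$, (\ref{bracket}) therefore gives $\la\beta,\xi\ra\le-s+C$. Hence $|\xi+s\beta|=o(s)$.

By Theorem \ref{strat}(ii), every $-\beta_a$ is less than $1$. So there is $\gamma\in(0,1)$ with $\max\xi_a\le\gamma s$ for large $s$, and $\diam(\Gamma\backslash N,h_t)=O(R^\gamma)$. By Lemma \ref{diam}, $\mathcal I$ is bounded. Now (\ref{final}) says both that $w$ is bounded below by a positive constant and that $\int_{s_0}^\infty w<\infty$. This contradiction completes the proof.
\end{proof}

\begin{remark}
We do not know whether the diameter assumption can be dropped from (i). Nor do we claim that the exponent in Theorem \ref{volume} is optimal when $\kappa\ge1$.
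\end{remark}

\section{Examples}\label{exa}

If $\n$ has a nilsoliton, say $\Ric=cI+D$ with $c<0$ and $D$ a derivation, then this metric attains the supremum in (\ref{kappa}) (see \cite{L2}). Since $\tr(\Ric D)=0$ by (\ref{mm}), we obtain
$$\kappa=\frac{\scal}{c}=m-\frac{(\tr D)^2}{\tr D^2}.$$
For such algebras, $\kappa$ is additive under direct sums and is unchanged by abelian factors.

\subsection{Dimension at most $5$}
All these algebras have nilsolitons \cite{L1}. Those without an abelian factor are listed in Table \ref{tab}, where $ij\to k$ stands for $[e_i,e_j]=e_k$. Tori are cross-sections of flat cylinders. Hence every nilmanifold of dimension at most $5$ is the cross-section of a thin end.

\begin{table}[ht]
$$\begin{array}{llc}
\hline
\text{brackets}&\text{eigenvalues of }D\text{ up to scale}&\text{optimal exponent }1+\kappa\\
\hline
12\to3&1,1,2&4/3\\
12\to3,\ 13\to4&1,2,3,4&5/3\\
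12\to5,\ 34\to5&1,1,1,1,2&3/2\\
12\to4,\ 13\to5&2,3,3,5,5&3/2\\
12\to4,\ 14\to5,\ 23\to5&3,4,6,7,10&12/7\\
12\to3,\ 13\to4,\ 23\to5&1,1,2,3,3&11/6\\
12\to3,\ 13\to4,\ 14\to5&2,9,11,13,15&11/6\\
12\to3,\ 13\to4,\ 14\to5,\ 23\to5&1,2,3,4,5&21/11\\
\hline
\end{array}$$
\caption{Volume growth of thin ends for $\dim\n\le5$}\label{tab}
\end{table}

\subsection{Higher dimensions}
The first obstruction appears in dimension $6$.

\begin{example}
Consider the brackets $[e_1,e_i]=e_{i+1}$ for $2\le i\le5$, $[e_2,e_3]=e_5$ and $[e_2,e_4]=e_6$. The structure constants are rational, so $N$ has lattices. If the basis is orthonormal, then $2\Ric=\operatorname{diag}(-4,-3,-1,-1,1,2)$, and so $\kappa\ge36/32$. None of these nilmanifolds is the cross-section of a thin end.
\end{example}

\begin{example}
The Heisenberg algebra of dimension $2q+1$ has $\kappa=q/(q+2)$, so all Heisenberg nilmanifolds occur. The product of two $3$-dimensional ones also occurs. The product of three has $\kappa=1$, and does not.
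\end{example}

\begin{example}
The brackets $[e_0,e_i]=\sqrt{i(p-i)}\,e_{i+1}$, for $1\le i<p$, define a nilsoliton on the standard filiform algebra of step $p$. With $a=p(p^2-1)/12$, we have $\scal=-a$ and $|\Ric|^2=a^2+a$. Thus $\kappa=a/(a+1)<1$, and nilmanifolds of every step occur.
\end{example}

\begin{thebibliography}{GLPS}

\bibitem[BL1]{BL1} C. B\"ohm, R. Lafuente, Immortal homogeneous Ricci flows, \emph{Invent. Math.} \textbf{212} (2018), 461--529.

\bibitem[BL2]{BL2} C. B\"ohm, R. Lafuente, Real geometric invariant theory, in \emph{Differential geometry in the large}, London Math. Soc. Lecture Note Ser. \textbf{463}, Cambridge Univ. Press.

\bibitem[B]{B} P. Buser, A note on the isoperimetric constant, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{15} (1982), 213--230.

\bibitem[CC1]{CC1} J. Cheeger, T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, \emph{Ann. of Math.} \textbf{144} (1996), 189--237.

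\bibitem[CC2]{CC2} J. Cheeger, T. Colding, On the structure of spaces with Ricci curvature bounded below I, \emph{J. Differential Geom.} \textbf{46} (1997), 406--480.

\bibitem[GLPS]{GLPS} G. Gibbons, H. L\"u, C. Pope, K. Stelle, Supersymmetric domain walls from metrics of special holonomy, \emph{Nuclear Phys. B} \textbf{623} (2002), 3--46.

\bibitem[H]{H} H.-J. Hein, Gravitational instantons from rational elliptic surfaces, \emph{J. Amer. Math. Soc.} \textbf{25} (2012), 355--393.

\bibitem[KW]{KW} V. Kapovitch, B. Wilking, Structure of fundamental groups of manifolds with Ricci curvature bounded below, arXiv:1105.5955.

\bibitem[L1]{L1} J. Lauret, Finding Einstein solvmanifolds by a variational method, \emph{Math. Z.} \textbf{241} (2002), 83--99.

\bibitem[L2]{L2} J. Lauret, Einstein solvmanifolds and nilsolitons, \emph{Contemp. Math.} \textbf{491} (2009), 1--35.

\bibitem[L3]{L3} J. Lauret, Einstein solvmanifolds are standard, \emph{Ann. of Math.} \textbf{172} (2010), 1859--1877.

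\bibitem[L4]{L4} J. Lauret, Ricci soliton solvmanifolds, \emph{J. reine angew. Math.} \textbf{650} (2011), 1--21.

\bibitem[LT]{LT} P. Li, L.-F. Tam, Harmonic functions and the structure of complete manifolds, \emph{J. Differential Geom.} \textbf{35} (1992), 359--383.

\bibitem[NPZ1]{NPZ1} D. Navarro, J. Pan, X. Zhu, Complete manifolds with nonnegative Ricci curvature and slow relative volume growth, arXiv:2604.14537.

\bibitem[NPZ2]{NPZ2} D. Navarro, J. Pan, X. Zhu, Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12, arXiv:2606.27724.

\bibitem[SC]{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, London Math. Soc. Lecture Note Ser. \textbf{289}, Cambridge Univ. Press, 2002.

\bibitem[S]{S} C. Sormani, Nonnegative Ricci curvature, small linear diameter growth and finite generation of fundamental groups, \emph{J. Differential Geom.} \textbf{54} (2000), 547--559.

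\bibitem[TY]{TY} G. Tian, S.-T. Yau, Complete K\"ahler manifolds with zero Ricci curvature I, \emph{J. Amer. Math. Soc.} \textbf{3} (1990), 579--609.

\bibitem[W]{W} G. Wei, Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups, \emph{Bull. Amer. Math. Soc.} \textbf{19} (1988), 311--313.

\bibitem[Y]{Y} S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and their applications to geometry, \emph{Indiana Univ. Math. J.} \textbf{25} (1976), 659--670.

\end{thebibliography}
\end{document}
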